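\documentclass[10pt]{amsart}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{assum}[thm]{Assumption}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\M}{\mathbb M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\rs}{\rightsquigarrow}
\newcommand{\vN}{\mathrm W^*}
\DeclareMathOperator{\vol}{vol}

\title[Non-perturbative free monotone transport]{Non-Perturbative Monotone Transport between Uniformly Convex Free Gibbs Laws}
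\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Brenier theorem for the free Gibbs laws of uniformly convex potentials, in any finite number of non-commuting variables and with no smallness condition. Any two such laws have exactly one optimal coupling for the Biane--Voiculescu distance. It is induced by the gradient of a convex function, which satisfies Caffarelli's contraction estimate and implements an isomorphism of the von Neumann algebras. The Brenier maps and the Wasserstein distances of the associated random matrix models converge to their free counterparts. Monotone transport was previously available for small perturbations of the quadratic potential, by the work of Guionnet--Shlyakhtenko. Our proof uses the propagation of displacement monotonicity, uniformly in the noise, from the theory of degenerate mean field games.
\end{abstract}

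\maketitle

\section{Introduction}

Free Gibbs laws describe the behavior, as $N\to\infty$, of $m$-tuples of Hermitian $N\times N$ random matrices distributed according to
\begin{equation}\label{eq:model}
\dd\mu_V^N(x)=\frac1{Z_V^N}\,e^{-N^2V(x)}\dd x .
\end{equation}
Here the potential $V$ is, for instance, the normalized trace of a non-commutative polynomial. The limit $\mu_V$ is a non-commutative law, that is, the collection of the moments of a tuple of self-adjoint operators in a tracial von Neumann algebra $(\cA,\tau)$. Biane and Voiculescu \cite{BV} equipped such laws with the distance
\begin{equation}\label{eq:BV}
d_{BV}(\mu_0,\mu_1)^2:=\inf\Big\{\sum_{i=1}^m\tau\big((X_i-Y_i)^2\big):\ X,Y\in\cA^m\text{ have laws }\mu_0,\mu_1\Big\},
\end{equation}
where the infimum also runs over the algebra. In Euclidean space, Brenier's theorem \cite{Bre} says that the optimal coupling of two absolutely continuous measures is unique and is given by the gradient of a convex function. Two basic questions of free transport theory are whether this remains true for free Gibbs laws, and whether \eqref{eq:BV} is the limit of the Wasserstein distances between the models \eqref{eq:model}. We refer to the discussions in \cite{GS14,JLS,GJNS}.

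For $m=1$ the problem \eqref{eq:BV} reduces to transport on the real line \cite{BV}. For $m\ge2$ nothing like Brenier's theorem can hold for arbitrary laws, since a transport map embeds one von Neumann algebra into the other. Moreover, optimal couplings may require algebras which cannot be approximated by matrices \cite{GJNS}, and matrix models need not reproduce the entropy and the distance simultaneously \cite{Jek25}. The known constructions of transport maps between free Gibbs laws rely either on (i) a \emph{smallness condition} or on (ii) a \emph{convexity condition}.

The first group originates in the work of Guionnet and Shlyakhtenko \cite{GS14}. They solved a free Monge--Amp\`ere equation by a fixed point argument, and obtained an analytic monotone map from the semicircular law to $\mu_V$ when $V$ is a small perturbation of the quadratic potential. Gradients of convex functions were later shown to be optimal for \eqref{eq:BV}, by Jekel--Li--Shlyakhtenko \cite{JLS} in a smooth setting and by Gangbo--Jekel--Nam--Shlyakhtenko \cite{GJNS} as part of a general duality theory. These works answer the two questions near the semicircular law.

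Under uniform convexity, the limit $\mu_V$ exists for interactions of any size \cite{GMS,GS09,Jek20}. Transport maps for classes of convex potentials were built by Dabrowski--Guionnet--Shlyakhtenko \cite{DGS} and by Jekel \cite{Jek22}, and they identify the associated algebras with free group factors. These maps are flows of time-dependent vector fields. They are in general neither gradients nor optimal, and they only bound \eqref{eq:BV} from above. As far as we know, both questions have remained open for general uniformly convex potentials.

In this paper we answer both affirmatively. We treat uniformly convex potentials that either have bounded Hessian or are trace polynomials of any degree. A typical example is
\begin{equation}\label{eq:example}
V(X)=\frac12\sum_{i=1}^m\tau(X_i^2)+\sum_{k=1}^r c_k\,\tau\big(L_k(X)^{2d_k}\big),
\end{equation}
with real affine forms $L_k$, integers $d_k\ge1$ and arbitrary coefficients $c_k\ge0$.

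\medskip

{\bf Overview of the results.} Let $\mu_0,\mu_1$ be the free Gibbs laws of two such potentials $V_0,V_1$. Theorem \ref{thm:main} provides a uniformly convex function $\varphi$ with Lipschitz gradient, defined consistently on all tracial von Neumann algebras, with the following properties.
\begin{itemize}
\item If $X$ has law $\mu_0$, then $Y=\nabla\varphi(X)$ has law $\mu_1$ and generates the same von Neumann algebra as $X$.
\item The pair $(X,Y)$ is the only optimal coupling in \eqref{eq:BV}. Competitors with no matrix approximations are allowed.
\item The Brenier couplings of the matrix models converge to $(X,Y)$, and $W_2(\mu^N_{V_0},\mu^N_{V_1})\to d_{BV}(\mu_0,\mu_1)$.
\item If $\nabla^2V_0\le b_0$ and $\nabla^2V_1\ge a_1$, the transport is $\sqrt{b_0/a_1}$-Lipschitz. This is the free version of Caffarelli's theorem \cite{Caf}.
\end{itemize}
As an application, Voiculescu's free entropy satisfies McCann's inequality $\chi((1-t)X+tY)\ge(1-t)\chi(X)+t\chi(Y)$ (Corollary \ref{cor:entropy}).

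The obstacle to extending \cite{GS14} by a continuity method is the absence of a regularity theory for the free Monge--Amp\`ere equation. A similar lack of elliptic estimates occurs for master equations of mean field games without idiosyncratic noise. Bansil, M\'esz\'aros and Mou \cite{BMM}, building on \cite{GMMZ,MM}, deal with it by pairing the differences of the states and of the momenta of two solutions of the Pontryagin system. This propagates displacement monotonicity without differentiating the equation. It also gives a Lipschitz bound independent of the noise, which allows short time solutions to be glued together. (For forward-backward equations the pairing itself is classical \cite{PW}, and \cite{CJR} uses monotonicity for dimension-free estimates in $N$-player games.)

This mechanism only needs a Hilbert space and an increasing family of projections, so it can be run with free noise in any tracial von Neumann algebra. We use it to construct a noisy Legendre transform of convex functions of non-commuting variables, with the same Hessian bounds as the exact Legendre transform. Alternating two such transforms gives a free Sinkhorn algorithm. Since nothing is lost in the bounds, they survive arbitrarily many iterations and the removal of the noise. Since they hold in every algebra, they certify optimality against every competitor in \eqref{eq:BV}.

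Several other ingredients are borrowed. Approximation by trace polynomials is taken from Jekel \cite{Jek20}, who proved the matrix part of Proposition \ref{prop:HJ} by alternating heat and Hopf--Lax steps. Our time discretization is that splitting, read as a Pontryagin system. Free forward-backward equations and free control problems appear in \cite{Dab,GJNP}. The entropic proof of Caffarelli's theorem is due to Fathi--Gozlan--Prod'homme \cite{FGP}, and the recursion for the Hessian bounds is that of Chewi--Pooladian \cite{CP} (see \cite{CDG} for Sinkhorn iterates). The $1/k$ bound for Sinkhorn's algorithm \cite{Leg} and the stability of bi-Lipschitz Brenier maps \cite{MBNW} are known, and we include their short proofs to track the dimension. Our contribution is the free Sinkhorn scheme and the proof that it solves the transport problem \eqref{eq:BV}.

\medskip

Section \ref{sec:2} fixes the framework and the hypotheses. In Section \ref{sec:3} we propagate monotonicity and construct the noisy Legendre transform. Section \ref{sec:4} gives estimates for the matrix models that are uniform in $N$. The main theorem is stated and proved in Section \ref{sec:5}.

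\section{Notation, framework and hypotheses}\label{sec:2}

We fix $m\ge1$. An \emph{algebra} is a von Neumann algebra $\cA$ with separable predual and a faithful normal tracial state $\tau$. \emph{Embeddings} are unital and trace preserving. We write $\cH(\cA)$ for the real Hilbert space of $m$-tuples of self-adjoint elements of $L^2(\cA,\tau)$, with
\[
\la X,Y\ra:=\sum_{i=1}^m\tau(X_iY_i),\qquad \|X\|^2:=\la X,X\ra .
\]
The largest operator norm of the $X_i$ is $\|X\|_\infty$, and the \emph{$R$-ball} is the set $\{\|X\|_\infty\le R\}$. The \emph{law} of a bounded tuple $X$ is the map $q\mapsto\tau(q(X))$ on non-commutative polynomials, and laws carry the topology of pointwise convergence. If $X$ and $X'$ have the same law, then $X\mapsto X'$ extends to a trace preserving isomorphism between the algebras $\vN(X)$ and $\vN(X')$ that they generate.

We set $\M_N:=\cH(M_N(\mathbb C))$, with the normalized trace. This Euclidean space has dimension $mN^2$. Gradients, volumes and the Wasserstein distance $W_2$ on $\M_N$ always refer to the norm $\|\cdot\|$. Random matrix tuples \emph{converge in law} if each of their normalized trace moments converges in probability.

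\subsection{Calculus of tracial maps}

A \emph{trace polynomial} is a linear combination of expressions $q_0(X)\tau(q_1(X))\cdots\tau(q_r(X))$, where the $q_j$ are monomials. It is \emph{scalar} if $q_0=1$ in every term. A \emph{polynomial map} is an $m$-tuple of trace polynomials with self-adjoint values. The next definition follows \cite{Jek20,Jek22}.

\begin{defin}
A \emph{tracial map} $F$ is a family of maps $F^\cA:\cH(\cA)\to\cH(\cA)$, one for each algebra, with a common Lipschitz constant and the following property. For all $R,\delta>0$ there is a polynomial map $Q$ such that $\|F(X)-Q(X)\|\le\delta$ on the $R$-ball of every algebra.

For maps $F_N:\M_N\to\M_N$, we write $F_N\rs F$ if $F$ is tracial, the $F_N$ have a common Lipschitz constant, and $\sup_{\|x\|_\infty\le R}\|F_N(x)-F(x)\|\to0$ for every $R$.
\end{defin}

By approximation, tracial maps commute with embeddings, and on each $R$-ball $\|F(X)\|$ is a continuous function of the law of $X$. If $F_N\rs F$, then $F_N$ and $F$ have linear growth, uniformly in $N$ and in the algebra.

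Let $S$ be a standard semicircular $m$-tuple, free from $\cA$, and let $E_\cA$ be the orthogonal projection onto $\cH(\cA)$. Let $S^N$ be the centered Gaussian vector in $\M_N$ with covariance $N^{-2}I$, which is a tuple of independent GUE matrices. We define
\[
P_tF(X):=E_\cA\big[F(X+\sqrt t\,S)\big],\qquad P_t^NF_N(x):=\E\big[F_N(x+\sqrt t\,S^N)\big].
\]
Neither operation increases Lipschitz constants.

\begin{lem}\label{lem:calculus}
\begin{enumerate}
\item The relation $\rs$ is preserved by linear combinations and compositions.
\item Suppose that $F^j_N\rs F^j$ for each $j$. Let $F_N$ and $F^\cA$ be maps with a common Lipschitz constant, such that $\|F_N(x)-F_N^j(x)\|\le\delta_j(1+\|x\|)$ and $\|F(X)-F^j(X)\|\le\delta_j(1+\|X\|)$, where $\delta_j\to0$. Then $F_N\rs F$.
\item If $F_N\rs F$, then $P_t^NF_N\rs P_tF$.
\end{enumerate}
\end{lem}

\begin{proof}
Statement (2) and the case of linear combinations follow from the triangle inequality. Let $F_N\rs F$ and $G_N\rs G$, with Lipschitz constant $L$. Choose a polynomial map $Q$ within $\delta$ of $G$ on the $R$-ball. It sends this ball into some $R'$-ball, on which we choose $Q'$ within $\delta$ of $F$. On the $R$-ball we then have $\|F\circ G-Q'\circ Q\|\le(L+1)\delta$ and
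\[
\|F_N\circ G_N-F\circ G\|\le L\|G_N-Q\|+\|F_N\circ Q-F\circ Q\|+L\|Q-G\|\le2L\delta+o(1).
\]
This proves (1).

For (3), recall the genus expansion given by Wick's formula (see \cite{Ceb} and \cite[Section 3]{Jek20}). If $Q$ is a polynomial map, then $P^N_tQ=\sum_{g\ge0}N^{-2g}Q_g$, a finite sum in which the polynomial maps $Q_g$ do not depend on $N$. The term $Q_0$ collects the pairings that are non-crossing and stay within each monomial, so $Q_0=P_tQ$. Hence $P_t^NQ-P_tQ\to0$ uniformly on $R$-balls.

Now choose $Q$ within $\delta$ of $F$ on the $(R+3\sqrt t)$-ball. Since $\|S\|_\infty=2$, we have $\|P_tF-P_tQ\|\le\delta$ on the $R$-ball, so $P_tF$ is tracial. The probability that $\|S^N\|_\infty>3$ tends to zero, and each moment of $\|S^N\|_\infty$ is bounded in $N$. By the Cauchy--Schwarz inequality, $\|P_t^NF_N-P_t^NQ\|\le\delta+o(1)$ on the $R$-ball, and (3) follows.
\end{proof}

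\subsection{Monotonicity and convexity}

\begin{defin}
Let $\kappa>0$. A map $G$ from a real Hilbert space to itself is \emph{$\kappa$-monotone} if
\begin{equation}\label{eq:mono}
\la G(X)-G(X'),X-X'\ra\ge\kappa\|G(X)-G(X')\|^2\qquad\text{for all }X,X'.
\end{equation}
A tracial map is $\kappa$-monotone if this holds in every algebra.
\end{defin}

This property is also called cocoercivity, and it implies that $G$ is $1/\kappa$-Lipschitz. On a commutative algebra, the elements of $\cH(\cA)$ are random vectors, and \eqref{eq:mono} is a quantitative form of the displacement monotonicity used in \cite{BMM}.

For a differentiable function $f$ on a Hilbert space, the notation $a\le\nabla^2f\le b$ stands for
\begin{equation}\label{eq:taylor}
\frac a2\|X'-X\|^2\le f(X')-f(X)-\la\nabla f(X),X'-X\ra\le\frac b2\|X'-X\|^2\qquad\text{for all }X,X'.
\end{equation}
We use two standard facts from convex analysis \cite{BC}. First, $0\le\nabla^2f\le1/\kappa$ if and only if $\nabla f$ is $\kappa$-monotone. Second, if \eqref{eq:taylor} holds with $a>0$, then $\nabla f$ is a $b$-Lipschitz bijection and the Legendre transform satisfies $1/b\le\nabla^2f^*\le1/a$. Expanding $f^*$ at the point $\nabla f(X)$ gives
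\begin{equation}\label{eq:gap}
\frac1{2b}\|Y-\nabla f(X)\|^2\le f(X)+f^*(Y)-\la X,Y\ra\le\frac1{2a}\|Y-\nabla f(X)\|^2 .
\end{equation}

\begin{defin}
A \emph{tracial function} $f$ is a family of differentiable functions $f^\cA:\cH(\cA)\to\R$ such that $f(0)=0$ and $\nabla f$ is a tracial map. Given also differentiable functions $f_N:\M_N\to\R$, we write $(f_N,f)\in\cC(a,b)$ if $\nabla f_N\rs\nabla f$ and all the functions $f_N$ and $f^\cA$ satisfy \eqref{eq:taylor}.
\end{defin}

Since $f(X)=\int_0^1\la\nabla f(sX),X\ra\dd s$, a tracial function is invariant under embeddings, and on each $R$-ball it is a continuous function of the law. In particular, it is invariant under unitary conjugation.

\subsection{Hypotheses on the potentials}

\begin{assum}\label{ass:V}
The potential $V$ is of one of the following two types, for some $a>0$.
\begin{enumerate}
\item \emph{Regular:} $V$ is a tracial function and $a\le\nabla^2V\le b$ in every algebra, for some $b<\infty$.
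\item \emph{Polynomial:} $V$ is a real-valued scalar trace polynomial with $V(0)=0$, and $V-\frac a2\|\cdot\|^2$ is convex on the bounded tuples of every algebra.
\end{enumerate}
\end{assum}

Up to an additive constant, \eqref{eq:example} is of the second type, because $Z\mapsto\tau(\theta(Z))$ is convex whenever $\theta:\R\to\R$ is convex.

For a set $\cO$ of laws, let $\Gamma_{N,R}(\cO)$ consist of the $x\in\M_N$ in the $R$-ball whose law lies in $\cO$. With our normalization of the volume, the free entropy of \cite{Voi} is
\[
\chi(X):=\sup_R\inf_{\cO}\limsup_{N\to\infty}\big(N^{-2}\log\vol\Gamma_{N,R}(\cO)+m\log N\big),
\]
where $\cO$ ranges over the neighborhoods of the law of $X$. We rely on the following result.

\begin{thm}[{\cite[Theorems 4.1 and 7.1]{Jek20}}]\label{thm:Jekel}
If $V$ is regular, random tuples with distribution $\mu_V^N$ converge in law to a bounded tuple. For this tuple, replacing $\limsup$ by $\liminf$ does not change $\chi$.
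\end{thm}

The limit law is the \emph{free Gibbs law} $\mu_V$. Lemma \ref{lem:truncation} below shows that the theorem also holds for polynomial potentials.

We also use two classical inequalities \cite{BL}. Let $\nu$ be a probability measure on a Euclidean space with density $e^{-f}$, where $f-\frac c2\|\cdot\|^2$ is convex and $c>0$. Then, for every $L$-Lipschitz function $u$ and every probability measure $\nu'$,
\begin{equation}\label{eq:classical}
\nu\Big(\Big|u-\int u\dd\nu\Big|>r\Big)\le2e^{-cr^2/(2L^2)},\qquad W_2(\nu',\nu)^2\le\frac2c\,H(\nu'|\nu),
\end{equation}
where $H$ is the relative entropy.

\subsection{Plan of the proof}

Three limits are involved: the size $N$ of the matrices, the number $k$ of Sinkhorn iterations, and the intensity $\eps$ of the noise. For fixed $k$ and $\eps$, we show that the iterates have tracial limits as $N\to\infty$, with Hessian bounds that hold in every algebra and do not degenerate with $k$ or $\eps$. Next, we show that $k\approx\eps^{-2}$ iterations transport one matrix model to the other up to an error $O(\sqrt\eps)$, uniformly in $N$. Finally, \eqref{eq:gap} turns this into an estimate on the maps themselves, and we let $\eps\to0$.

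\section{Propagation of monotonicity and the noisy Legendre transform}\label{sec:3}

In this section we fix $\eps>0$ and set $\lambda:=N^2/\eps$. In the first two subsections we also fix $T,\kappa>0$ and $(g_N,g)\in\cC(0,1/\kappa)$.

\subsection{The Pontryagin system}

Let $n$ be an integer such that $h:=T/n<\kappa$. We work in two settings at once.
\begin{itemize}
\item \emph{Free setting.} Start from an arbitrary algebra $\cA_0$, and let $\cA_{k+1}$ be generated by $\cA_k$ and a standard semicircular tuple $S_{k+1}$ free from it. Set $\cH_k:=\cH(\cA_k)$, $\xi_k:=\sqrt{\eps h}\,S_k$, $G:=\nabla g$ and $P:=P_{\eps h}$.
\item \emph{Matrix setting.} Let $B$ be a Brownian motion in $\M_N$ with covariance $tI/\lambda$ and filtration $(\mathcal F_t)$. Set $\cH_k:=L^2(\mathcal F_{kh};\M_N)$, $\xi_k:=B_{kh}-B_{(k-1)h}$, $G:=\nabla g_N$ and $P:=P^N_{\eps h}$. Maps on $\M_N$ act pointwise on random variables.
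\end{itemize}
Let $E_k$ be the orthogonal projection onto $\cH_k$. In both settings $G$ is $\kappa$-monotone on $\cH_n$. Moreover, for $F$ tracial, respectively Lipschitz on $\M_N$,
\begin{equation}\label{eq:markov}
E_k\big[F(Z+\xi_{k+1})\big]=PF(Z),\qquad Z\in\cH_k .
\end{equation}
The Pontryagin system for a quadratic running cost and a final cost with gradient $G$ is
\begin{equation}\label{eq:FB}
X_{j+1}=X_j-hY_j+\xi_{j+1}\quad(k\le j<n),\qquad Y_j=E_j\big[G(X_n)\big]\quad(k\le j\le n),
\end{equation}
with a given initial state $X_k\in\cH_k$.

\begin{prop}\label{prop:propagation}
The difference $(\bar X,\bar Y)$ of two solutions of \eqref{eq:FB} satisfies
\[
\la\bar X_k,\bar Y_k\ra\ge\big(\kappa+(n-k)h\big)\|\bar Y_k\|^2 .
\]
\end{prop}

\begin{proof}
The noise cancels in the difference, so $\bar X_{j+1}=\bar X_j-h\bar Y_j$ belongs to $\cH_j$. As $E_j\bar Y_{j+1}=\bar Y_j$, we get
\[
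\la\bar X_{j+1},\bar Y_{j+1}\ra=\la\bar X_j,\bar Y_j\ra-h\|\bar Y_j\|^2 .
\]
Summing over $j$ and using \eqref{eq:mono} at the final step gives
\[
\la\bar X_k,\bar Y_k\ra\ge\kappa\|\bar Y_n\|^2+h\sum_{j=k}^{n-1}\|\bar Y_j\|^2 .
\]
Finally, $\|\bar Y_j\|\ge\|\bar Y_k\|$ because $\bar Y_k=E_k\bar Y_j$.
\end{proof}

This a priori bound lets us repeat a one-step fixed point argument over the whole horizon.

\begin{lem}\label{lem:gluing}
In both settings, the backward recursion
\begin{equation}\label{eq:recursion}
U_n=G,\qquad U_k(x)=(PU_{k+1})\big(x-hU_k(x)\big)
\end{equation}
has a unique solution, and the feedback $Y_j=U_j(X_j)$ solves \eqref{eq:FB}. Each $U_k$ is a gradient and is $(\kappa+(n-k)h)$-monotone. If $U_{k,N}$ denotes the map of the matrix setting and $U_k$ that of the free setting, then $U_{k,N}\rs U_k$.
\end{lem}

\begin{proof}
Suppose that the claims hold for the indices larger than $k$. Then $PU_{k+1}$ is $1/\kappa$-Lipschitz, so $y\mapsto(PU_{k+1})(x-hy)$ is a contraction with ratio $h/\kappa$. Its fixed point $U_k(x)$ is Lipschitz in $x$ with constant at most $1/(\kappa-h)$. The $j$th Picard iterate starting from zero is within $C(h/\kappa)^j(1+\|x\|)$ of $U_k(x)$, with $C$ independent of $N$ and of the algebra. Lemma \ref{lem:calculus} therefore gives $U_{k,N}\rs U_k$.

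Define $X_j$ forward in time with $Y_j=U_j(X_j)$. By \eqref{eq:markov} and \eqref{eq:recursion}, $E_jY_{j+1}=(PU_{j+1})(X_j-hY_j)=Y_j$. Thus \eqref{eq:FB} holds, and Proposition \ref{prop:propagation} gives the monotonicity of $U_k$.

Finally, write $U_{k+1}=\nabla f$ with $f$ convex. Then $PU_{k+1}=\nabla\tilde f$ for the convex function $\tilde f(x):=f(x+\sqrt{\eps h}\,S)$, respectively $\tilde f(x):=\E f(x+\sqrt{\eps h}\,S^N)$. Equation \eqref{eq:recursion} says that $U_k$ is the gradient of the Moreau envelope $x\mapsto\min_y\{\tilde f(x-hy)+\frac h2\|y\|^2\}$.
\end{proof}

\subsection{Passage to continuous time}

The same monotonicity controls the discretization error.

\begin{lem}\label{lem:K}
Let $G$ be $\kappa$-monotone on a Hilbert space, and let $K,K'$ be bounded non-negative operators. If $\eta=G(\zeta-K\eta)$ and $\eta'=G(\zeta-K'\eta')$, then
\[
\kappa\|\eta-\eta'\|\le\|K-K'\|\,\|\eta'\|,\qquad\|\eta\|\le\big(1+\|K\|/\kappa\big)\|G(\zeta)\| .
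\]
\end{lem}

\begin{proof}
Put $\bar\eta:=\eta-\eta'$. By \eqref{eq:mono},
\[
\kappa\|\bar\eta\|^2\le\la\bar\eta,(K'-K)\eta'\ra-\la\bar\eta,K\bar\eta\ra\le\|\bar\eta\|\,\|K-K'\|\,\|\eta'\| .
\]
The second bound follows from the first with $K'=0$ and $\eta'=G(\zeta)$.
\end{proof}

\begin{prop}\label{prop:HJ}
Let
\[
v_N(t,x):=-\frac1\lambda\log\E\big[e^{-\lambda g_N(x+B_T-B_t)}\big],\qquad(t,x)\in[0,T]\times\M_N .
\]
There is a tracial function $v$ such that $(v_N(0,\cdot),v)\in\cC\big(0,\frac1{\kappa+T}\big)$.
\end{prop}

\begin{proof}
Write $U^{(n)}$ and $U_N^{(n)}$ for the maps $U_0$ and $U_{0,N}$ obtained with $n$ steps. In either setting, if $X_0=x$, then $\eta:=G(X_n)$ satisfies $Y_0=E_0\eta$ and
\[
\eta=G(\zeta-K_n\eta),\qquad\text{where}\quad\zeta:=x+\sum_{k=1}^n\xi_k,\quad K_n:=h\sum_{k=0}^{n-1}E_k .
\]
We have $0\le K_n\le T$ and $\|\zeta\|^2=\|x\|^2+m\eps T$. By Lemma \ref{lem:K}, $\|\eta\|\le C(1+\|x\|)$. Here and below, $C$ is independent of $n$, $N$ and the algebra.

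{\it Step 1.} Consider the free setting with $2n$ steps of length $h/2$. The sum $\xi_{2k+1}+\xi_{2k+2}$ is a semicircular tuple of variance $\eps h$, free from $\cA_{2k}$. So \eqref{eq:markov} holds for these increments and the projections $E_{2k}$, and the $n$-step system can be realized in the same space, with the same $\zeta$. Then
\[
K_{2n}-K_n=\frac h2\sum_{k=0}^{n-1}(E_{2k+1}-E_{2k}),
\]
which is $h/2$ times an orthogonal projection. Lemma \ref{lem:K} yields
\[
\|U^{(2n)}(x)-U^{(n)}(x)\|\le C(1+\|x\|)/n .
\]
Hence, along powers of two, $U^{(n)}$ converges to a map $U$ with error at most $C(1+\|x\|)/n$. By Lemma \ref{lem:gluing}, $U$ is $(\kappa+T)$-monotone. In each algebra it is a limit of gradients, uniformly on bounded sets, so $U=\nabla v$ with $v(0)=0$.

{\it Step 2.} Consider the matrix setting. The function $v_N$ is smooth for $t<T$, where it solves
\[
\partial_tv_N+\frac1{2\lambda}\Delta v_N=\frac12\|\nabla v_N\|^2,
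\]
and $\nabla v_N$ is continuous up to $t=T$. It is convex in $x$ by Pr\'ekopa's theorem, and $\nabla^2v_N\le1/\kappa$ by H\"older's inequality. Thus the equation $\dd X_t=-\nabla v_N(t,X_t)\dd t+\dd B_t$, $X_0=x$, has a strong solution. By It\^o's formula, $\nabla v_N(t,X_t)$ is a square integrable martingale. Its final value $\eta'=G(X_T)$ therefore satisfies
\[
\eta'=G(\zeta-K\eta'),\qquad\E\eta'=\nabla v_N(0,x),\qquad\text{where}\quad K:=\int_0^T\E[\,\cdot\,|\mathcal F_t]\dd t .
\]
We have
\[
K-K_n=\int_0^h\sum_{k=0}^{n-1}\big(\E[\,\cdot\,|\mathcal F_{kh+s}]-\E[\,\cdot\,|\mathcal F_{kh}]\big)\dd s .
\]
The integrand is an orthogonal projection, so $\|K-K_n\|\le h$. Lemma \ref{lem:K} gives
\[
\|\nabla v_N(0,x)-U_N^{(n)}(x)\|\le C(1+\|x\|)/n .
\]
It follows that $\nabla v_N(0,\cdot)$ is $(\kappa+T)$-monotone. Since $U^{(n)}_N\rs U^{(n)}$, Lemma \ref{lem:calculus}(2) shows that $\nabla v_N(0,\cdot)\rs U$.
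\end{proof}

\subsection{The noisy Legendre transform}

For a uniformly convex function $f_N$ on $\M_N$, define
\[
\Lambda_Nf_N(x):=\frac1\lambda\log\int_{\M_N}e^{\lambda(\la x,y\ra-f_N(y))}\dd y .
\]

\begin{cor}\label{cor:Legendre}
If $(f_N,f)\in\cC(a,b)$ with $0<a<b$, there is a tracial function $f^\sharp$ such that $(\Lambda_Nf_N,f^\sharp)\in\cC(1/b,1/a)$.
\end{cor}

\begin{proof}
Apply Proposition \ref{prop:HJ} with
\[
g_N=f_N-\frac a2\|\cdot\|^2,\qquad g=f-\frac a2\|\cdot\|^2,\qquad\kappa=\frac1{b-a},\qquad T=\frac1a .
\]
Completing the square shows that $\Lambda_Nf_N(x)=\frac1{2a}\|x\|^2-v_N(0,x/a)$ up to an additive constant. We set $f^\sharp(X):=\frac1{2a}\|X\|^2-v(X/a)$. Both functions have Hessian at most $1/a$ and at least
\[
\frac1a-\frac1{a^2(\kappa+T)}=\frac1a-\frac{b-a}{ab}=\frac1b .\qedhere
\]
\end{proof}

\section{Dimension-free estimates for the matrix models}\label{sec:4}

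\subsection{Reduction to regular potentials}

The first lemma is standard (compare \cite{GMS,Jek20}). We prove it because we need to know what the radius depends on.

\begin{lem}\label{lem:tight}
Let $V$ satisfy Assumption \ref{ass:V}. Then $\sup_N\int\|x\|^4\dd\mu_V^N<\infty$. Moreover, there is $R$, depending only on $m$, $a$ and $\|\nabla V(0)\|$, such that the $\mu_V^N$-measure of the $R$-ball tends to one.
\end{lem}

\begin{proof}
Integration by parts gives $\int\la\nabla V(x),x\ra\dd\mu_V^N=m$, and convexity gives $\la\nabla V(x),x\ra\ge a\|x\|^2-\|\nabla V(0)\|\,\|x\|$. This bounds the second moment in terms of the stated quantities. The fourth moment is then bounded by \eqref{eq:classical} with $c=aN^2$.

By unitary invariance, the mean of $x_i$ is a scalar matrix $c_iI$, and $c_i^2$ is at most the second moment. For a unit vector $w\in\mathbb C^N$, the function $x\mapsto w^*(x_i-c_iI)w$ is centered and $\sqrt N$-Lipschitz. The unit sphere has a $1/4$-net with at most $9^{2N}$ points, and the norm of a Hermitian matrix is at most twice the largest modulus of its quadratic form on this net. Hence the operator norm of $x_i-c_iI$ exceeds $2r$ with probability at most $2\cdot9^{2N}e^{-aNr^2/2}$. It remains to take $r$ large.
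\end{proof}

\begin{lem}\label{lem:truncation}
Let $V$ be a polynomial potential with convexity constant $a$, and let $a/2\le\tilde a<a$. There is a regular potential $\tilde V$ with convexity constant $\tilde a$ such that the total variation distance and the $W_2$ distance between $\mu_V^N$ and $\mu_{\tilde V}^N$ tend to zero.
\end{lem}

\begin{proof}
Let $R$ be the radius of Lemma \ref{lem:tight} for the parameters $m$, $a/2$ and $\|\nabla V(0)\|$. Choose a real function $\omega\in C_c^\infty(\R)$ with $\omega(s)=s$ for $|s|\le2R+1$. Choose a smooth function $\theta$ that vanishes on $[-R,R]$, with $0\le\theta''\le1$ and $\theta''(s)=1$ for $|s|\ge3R/2$. For bounded $X$, set
\[
\tilde V(X):=V(\omega(X))+M\sum_{i=1}^m\tau(\theta(X_i)),
\]
where $\omega$ acts on each coordinate and $M$ will be chosen large.

{\it Step 1.} We estimate the Hessian of the first term. Write $\omega$ as a Fourier integral and use Duhamel's formula
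\[
\frac{\mathrm d}{\mathrm dt}\Big|_{t=0}e^{\mathrm ir(Z+tD)}=\mathrm ir\int_0^1e^{\mathrm isrZ}De^{\mathrm i(1-s)rZ}\dd s .
\]
This shows that $X\mapsto\omega(X)$ is $C^2$ in operator norm. By H\"older's inequality, its differentials satisfy
\[
\|\omega'_X[D]\|\le C\|D\|,\qquad\|\omega_X''[D,D']\|_{L^1}\le C\|D\|\,\|D'\|,
\]
uniformly in $X$ and in the algebra. The tuple $\omega(X)$ stays in a fixed operator norm ball. On that ball $\nabla V$ is bounded in operator norm, and the Hessian of $V$ is a bounded form on $L^2$. Therefore the Hessian $\mathcal Q$ of $V\circ\omega$ at $X$ satisfies $|\mathcal Q[D,D']|\le C\|D\|\,\|D'\|$.

Let $e_i$ be the spectral projection of $X_i$ for $[-2R,2R]$. Split a bounded tuple $D$ orthogonally as $D^0+D^1$, with $D^0_i:=e_iD_ie_i$. The operator $X_i+tD_i^0$ commutes with $e_i$, and for small $t$ its $e_i$-block has norm at most $2R+1$. Hence $\omega(X+tD^0)=\omega(X)+tD^0$, and $\mathcal Q[D^0,D^0]\ge a\|D^0\|^2$. Consequently,
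\[
\mathcal Q[D,D]\ge a\|D^0\|^2-2C\|D^0\|\,\|D^1\|-C\|D^1\|^2 .
\]

{\it Step 2.} Let $\sigma_i$ be the joint spectral measure of left and right multiplication by $X_i$, in the vector $D_i$. It has total mass $\tau(D_i^2)$, and mass $\tau((D_i^1)^2)$ outside $[-2R,2R]^2$. We have
\[
\frac{\mathrm d^2}{\mathrm dt^2}\Big|_{t=0}\tau\big(\theta(X_i+tD_i)\big)=\iint\frac{\theta'(s)-\theta'(s')}{s-s'}\dd\sigma_i(s,s').
\]
Indeed, this is a direct computation for polynomials, and it extends by $C^2$ approximation on a compact interval. The integrand is the average of $\theta''$ between $s$ and $s'$. It lies in $[0,1]$, and it is at least $1/7$ outside $[-2R,2R]^2$. So the Hessian of the second term of $\tilde V$ lies between $\frac M7\|D^1\|^2$ and $M\|D\|^2$. By Young's inequality, for $M$ large we obtain $\tilde a\le\nabla^2\tilde V\le C+M$ on bounded tuples.

{\it Step 3.} It follows that $\tilde V$ and its gradient
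\[
\nabla\tilde V(X)=\omega'_X\big[\nabla V(\omega(X))\big]+M\theta'(X)
\]
extend by continuity to $\cH(\cA)$, with the same bounds. On each operator norm ball the gradient is a uniform limit of polynomial maps: truncate the Fourier integral, expand the exponentials, and approximate $\omega$ and $\theta'$ by polynomials. Thus $\tilde V$ is regular.

Finally, $\tilde V=V$ on the $R$-ball, so $\nabla\tilde V(0)=\nabla V(0)$. By Lemma \ref{lem:tight}, both $\mu_V^N$ and $\mu^N_{\tilde V}$ give this ball probability tending to one, and their conditional laws on it agree. They can therefore be coupled so as to coincide with probability tending to one. The fourth moment bound gives the convergence in $W_2$.
\end{proof}

\subsection{Sinkhorn iterations}

Let $V_0,V_1$ be regular potentials, with $a_i\le\nabla^2V_i\le b_i$, and write $\mu_i^N:=\mu_{V_i}^N$. For $\eps\in(0,1]$, set $\lambda=N^2/\eps$ as before and
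\begin{equation}\label{eq:constants}
\alpha:=\sqrt{a_0/b_1},\qquad\beta:=\sqrt{b_0/a_1},\qquad\alpha_\eps:=(\alpha^{-1}+\eps b_1)^{-1}.
\end{equation}
Note that $\alpha_\eps<\alpha\le\beta$. Starting from $\psi_0^N(y):=\frac1{2\beta}\|y\|^2$, define
\begin{equation}\label{eq:sinkhorn}
\begin{aligned}
\phi_k^N(x)&:=\frac1\lambda\log\int e^{\lambda(\la x,y\ra-\psi_k^N(y))}\dd\mu_1^N(y),\\
\psi_{k+1}^N(y)&:=\frac1\lambda\log\int e^{\lambda(\la x,y\ra-\phi_k^N(x))}\dd\mu_0^N(x).
\end{aligned}
\end{equation}

\begin{lem}\label{lem:invariant}
For every $k\ge0$ there are tracial functions $\phi_k,\psi_k$ such that
\[
(\phi_k^N,\phi_k)\in\cC(\alpha_\eps,\beta),\qquad(\psi_k^N,\psi_k)\in\cC\big((\beta+\eps b_0)^{-1},\alpha^{-1}\big).
\]
\end{lem}

\begin{proof}
Up to additive constants, $\phi_k^N=\Lambda_N(\psi_k^N+\eps V_1)$ and $\psi^N_{k+1}=\Lambda_N(\phi_k^N+\eps V_0)$. The claim for $\psi_0$ is clear. Assume it for $\psi_k$. Since
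\[
\frac1{\beta+\eps b_0}+\eps a_1\ge\frac1\beta-\frac{\eps b_0}{\beta^2}+\eps a_1=\frac1\beta,
\]
the pair $(\psi_k^N+\eps V_1,\psi_k+\eps V_1)$ belongs to $\cC(1/\beta,1/\alpha_\eps)$. Corollary \ref{cor:Legendre} gives the claim for $\phi_k$. Similarly,
\[
\alpha_\eps+\eps a_0\ge\alpha-\eps b_1\alpha^2+\eps a_0=\alpha,
\]
so $(\phi_k^N+\eps V_0,\phi_k+\eps V_0)\in\cC(\alpha,\beta+\eps b_0)$. Corollary \ref{cor:Legendre} gives the claim for $\psi_{k+1}$.
\end{proof}

The relative entropies in the next proof are of order $N^2$. This factor cancels exactly against the constant in Talagrand's inequality.

\begin{lem}\label{lem:rate}
There is $C$, independent of $N$, $\eps$ and $k\ge1$, such that
\[
W_2\big((\nabla\phi_k^N)_\#\mu_0^N,\mu_1^N\big)\le\sqrt{m\beta\eps}+\frac C{\sqrt{\eps k}} .
\]
\end{lem}

\begin{proof}
Write $\mu:=\mu_0^N$ and $\nu:=\mu_1^N$, and consider
\[
\pi_k:=e^{\lambda(\la x,y\ra-\phi^N_k(x)-\psi^N_k(y))}\,\mu\otimes\nu,\qquad\pi'_k:=e^{\lambda(\la x,y\ra-\phi^N_k(x)-\psi^N_{k+1}(y))}\,\mu\otimes\nu .
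\]
By \eqref{eq:sinkhorn} these are probability measures. The marginals of $\pi_k$ are $(\mu,\hat\nu_k)$ and those of $\pi'_k$ are $(\hat\mu_k,\nu)$, where
\[
\hat\nu_k=e^{\lambda(\psi^N_{k+1}-\psi^N_k)}\nu,\qquad\hat\mu_k=e^{\lambda(\phi^N_{k+1}-\phi^N_k)}\mu .
\]
Relative entropy decreases when passing to a marginal, so
\begin{equation}\label{eq:chain}
H(\hat\nu_{k+1}|\nu)\le H(\pi_{k+1}|\pi'_k)=H(\mu|\hat\mu_k)\le H(\pi_k|\pi'_k)=H(\hat\nu_k|\nu).
\end{equation}
The numbers $J_k:=\int\phi^N_k\dd\mu+\int\psi^N_k\dd\nu$ are finite, since the integrands have quadratic growth. They satisfy
\[
\lambda(J_k-J_{k+1})=H(\mu|\hat\mu_k)+H(\nu|\hat\nu_k)\ge H(\hat\nu_{k+1}|\nu).
\]
Summing and using \eqref{eq:chain}, we find $kH(\hat\nu_k|\nu)\le\lambda(J_0-J_k)$.

Young's inequality gives $\phi_0^N(x)\le\frac\beta2\|x\|^2$. Jensen's inequality, applied to the total mass of $\pi_k$, gives $J_k\ge\iint\la x,y\ra\dd\mu\dd\nu$. Hence $J_0-J_k\le C$ by Lemma \ref{lem:tight}. By \eqref{eq:classical},
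\[
W_2(\hat\nu_k,\nu)^2\le\frac2{a_1N^2}\cdot\frac{C\lambda}k=\frac{2C}{a_1\eps k}.
\]

Differentiating \eqref{eq:sinkhorn} shows that, under $\pi_k$, the conditional law of $y$ given $x$ has mean $\nabla\phi_k^N(x)$ and covariance $\lambda^{-1}\nabla^2\phi_k^N(x)$. By Lemma \ref{lem:invariant},
\[
W_2\big((\nabla\phi_k^N)_\#\mu,\hat\nu_k\big)^2\le\int\|y-\nabla\phi_k^N(x)\|^2\dd\pi_k\le\frac{mN^2\beta}\lambda=m\beta\eps .
\]
The triangle inequality concludes the proof.
\end{proof}

\subsection{Approximation of the Brenier maps}

We now let $V_0,V_1$ be of either type in Assumption \ref{ass:V}. If $V_i$ is polynomial, we fix $\tilde V_i$ as in Lemma \ref{lem:truncation}, and otherwise we put $\tilde V_i:=V_i$. The constants \eqref{eq:constants} are computed from $\tilde V_0$ and $\tilde V_1$. We keep the notation $\mu_i^N=\mu_{V_i}^N$ for the original models, and we denote by $\cT_N$ the Brenier map from $\mu_0^N$ to $\mu_1^N$.

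\begin{prop}\label{prop:approx}
There is a constant $C$ with the following property. For every $\eps\in(0,1]$ there is a tracial function $\varphi_\eps$ such that $\alpha_\eps\le\nabla^2\varphi_\eps\le\beta$ in every algebra and
\[
\limsup_{N\to\infty}\|\cT_N-\nabla\varphi_\eps\|_{L^2(\mu_0^N)}\le C\sqrt\eps .
\]
\end{prop}

\begin{proof}
Run \eqref{eq:sinkhorn} for $\tilde V_0,\tilde V_1$ up to $k=\lceil\eps^{-2}\rceil$, and let $\varphi_\eps:=\phi_k$. Since $\nabla\phi_k^N$ is $\beta$-Lipschitz, Lemmas \ref{lem:rate} and \ref{lem:truncation} give
\[
\limsup_{N\to\infty}w_N\le C\sqrt\eps,\qquad\text{where}\quad w_N:=W_2\big((\nabla\phi_k^N)_\#\mu_0^N,\mu_1^N\big).
\]
As $\nabla\phi_k^N$ is a bijection, some coupling $\pi$ of $\mu_0^N$ and $\mu_1^N$ satisfies $\int\|y-\nabla\phi_k^N(x)\|^2\dd\pi=w_N^2$. Let
\[
D(x,y):=\phi_k^N(x)+(\phi_k^N)^*(y)-\la x,y\ra .
\]
The Brenier coupling maximizes the integral of $\la x,y\ra$ among all couplings, so it minimizes that of $D$. By \eqref{eq:gap},
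\[
\frac1{2\beta}\|\cT_N-\nabla\phi_k^N\|_{L^2(\mu_0^N)}^2\le\int D(x,\cT_Nx)\dd\mu_0^N\le\int D\dd\pi\le\frac{w_N^2}{2\alpha_\eps}.
\]
The constant $\alpha_\eps$ is bounded away from zero for $\eps\le1$. Finally, $\nabla\phi_k^N\rs\nabla\varphi_\eps$, linear growth and Lemma \ref{lem:tight} imply that $\|\nabla\phi_k^N-\nabla\varphi_\eps\|_{L^2(\mu_0^N)}\to0$.
\end{proof}

\section{Existence and uniqueness of the free monotone transport}\label{sec:5}

We can now remove the noise.

\begin{thm}\label{thm:main}
Let $V_0,V_1$ satisfy Assumption \ref{ass:V}, and let $\mu_0,\mu_1$ be their free Gibbs laws. There are constants $0<\alpha\le\beta$ and differentiable functions $\varphi^\cA:\cH(\cA)\to\R$, with $\alpha\le\nabla^2\varphi\le\beta$, such that $\varphi$ is invariant under embeddings and $\nabla\varphi$ commutes with them. For every tuple $X$ of law $\mu_0$, in any algebra $\cA$, the tuple $Y:=\nabla\varphi(X)$ has the following properties.
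\begin{enumerate}
\item $Y$ is bounded, has law $\mu_1$, and $\vN(Y)=\vN(X)$.
\item Every tuple $Y'$ of law $\mu_1$ in $\cA$ satisfies
\[
\|X-Y'\|^2\ge\|X-Y\|^2+\frac1\beta\|Y-Y'\|^2 .
\]
In particular, $d_{BV}(\mu_0,\mu_1)=\|X-Y\|$, and every optimal coupling has the same joint law as $(X,Y)$.
\item If $x$ has distribution $\mu_0^N$, then $(x,\cT_Nx)$ converges in law to $(X,Y)$. Moreover,
\[
\lim_{N\to\infty}W_2(\mu_0^N,\mu_1^N)=d_{BV}(\mu_0,\mu_1).
\]
\item If both potentials are regular, one can take $\alpha=\sqrt{a_0/b_1}$ and $\beta=\sqrt{b_0/a_1}$. If $V_0$ is regular and $V_1$ is of either type, then every $X'$ of law $\mu_0$ in $\cA$ satisfies
\[
\|\nabla\varphi(X)-\nabla\varphi(X')\|\le\sqrt{b_0/a_1}\,\|X-X'\| .
\]
\end{enumerate}
\end{thm}

\begin{proof}
Let $f_n$ be the function $\varphi_\eps$ of Proposition \ref{prop:approx} for $\eps=1/n$. Put $F_n:=\nabla f_n$ and $\delta_n:=C/\sqrt n$, with $C$ as in that proposition.

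{\it Step 1. Construction of $\varphi$.} Let $X$ have law $\mu_0$. Under $\mu_0^N$, the quantity $\|F_n(x)-F_l(x)\|$ converges in probability to $\|F_n(X)-F_l(X)\|$. By Fatou's lemma and Proposition \ref{prop:approx},
\[
\|F_n(X)-F_l(X)\|\le\liminf_{N\to\infty}\|F_n-F_l\|_{L^2(\mu_0^N)}\le\delta_n+\delta_l .
\]
Hence $F_n(X)$ converges to some $Y\in\cH(\vN(X))$, and $\|F_n(X)-Y\|\le\delta_n$.

The number $\|F_n(0)\|$ does not depend on the algebra, and it is at most $\|F_n(X)\|+\beta\|X\|$. So $f_n(Z)$ and $F_n(Z)$ are bounded in $n$, for each $Z$ in each algebra. Fix a non-principal ultrafilter on $\mathbb N$. Along it, let $\varphi(Z)$ be the limit of $f_n(Z)$, and let $F(Z)$ be the weak limit of $F_n(Z)$. The inequalities \eqref{eq:taylor} pass to the limit. They show that $\varphi$ is differentiable, that $\nabla\varphi=F$, and that $\alpha\le\nabla^2\varphi\le\beta$. Embeddings act as linear isometries on the spaces $\cH(\cA)$, so compatibility with them also passes to the limit. By construction, $\nabla\varphi(X)=Y$.

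{\it Step 2. The law of $(X,Y)$.} Let $R$ be a radius given by Lemma \ref{lem:tight} for both potentials. Then $\|X\|_\infty\le R$, and the sets
\[
\Omega_N:=\{x\in\M_N:\ \|x\|_\infty\le R,\ \|\cT_Nx\|_\infty\le R\}
\]
satisfy $\mu_0^N(\Omega_N)\to1$. Choose a polynomial map $Q_n$ within $\delta_n$ of $F_n$ on the $R$-ball. Then
\begin{equation}\label{eq:poly}
\|Q_n(X)-Y\|\le2\delta_n,\qquad\limsup_{N\to\infty}\int_{\Omega_N}\|\cT_N-Q_n\|^2\dd\mu_0^N\le4\delta_n^2 .
\end{equation}
Let $\Pi$ apply the function $s\mapsto\max(-R,\min(s,R))$ to each coordinate. This is the nearest point projection of $\cH(\cA)$ onto the $R$-ball, which is closed and convex. On $\Omega_N$ we therefore have
\begin{equation}\label{eq:clip}
\|Q_n-\Pi Q_n\|\le\|\cT_N-Q_n\|,\qquad\|\cT_N-\Pi Q_n\|\le\|\cT_N-Q_n\| .
\end{equation}
By the Weierstrass theorem, on the $R$-ball $\Pi Q_n$ is a uniform limit of polynomial maps in operator norm. So, for fixed $n$, the triple $(x,Q_n(x),\Pi Q_n(x))$ converges in law to $(X,Q_n(X),\Pi Q_n(X))$.

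The first inequality in \eqref{eq:clip} and \eqref{eq:poly} now give $\|Q_n(X)-\Pi Q_n(X)\|\le2\delta_n$. Hence $\|\Pi Q_n(X)-Y\|\le4\delta_n$, and $Y$ lies in the $R$-ball. For a monomial $q$ in $2m$ variables, the function $\tau(q(\cdot,\cdot))$ is Lipschitz for $\|\cdot\|$ on the $R$-ball, with a constant $C_q$ independent of the algebra. Using the second inequality in \eqref{eq:clip}, we get
\[
\limsup_{N\to\infty}\int_{\Omega_N}\big|\tau(q(x,\cT_Nx))-\tau(q(X,Y))\big|\dd\mu_0^N\le6C_q\delta_n .
\]
Since $n$ is arbitrary, $(x,\cT_Nx)$ converges in law to $(X,Y)$. As $\cT_Nx$ has distribution $\mu_1^N$, the law of $Y$ is $\mu_1$. The fourth moment bounds of Lemma \ref{lem:tight} also yield
\begin{equation}\label{eq:cost}
W_2(\mu_0^N,\mu_1^N)^2=\int\|x-\cT_Nx\|^2\dd\mu_0^N\longrightarrow\|X-Y\|^2 .
\end{equation}

{\it Step 3. The generated algebras.} The tuple $Y$ is bounded and belongs to $\cH(\vN(X))$, so $\vN(Y)\subset\vN(X)$. Since $\nabla\varphi$ is a bijection of $\cH(\vN(Y))$, there is $Z\in\cH(\vN(Y))$ with $\nabla\varphi(Z)=Y$. Since $\nabla\varphi$ is injective on $\cH(\cA)$, we have $Z=X$. This proves (1).

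{\it Step 4. Optimality and uniqueness.} Let $Y'$ have law $\mu_1$. The isomorphism $\vN(Y)\to\vN(Y')$ sends $X$ to a tuple $X'$ such that
\[
\nabla\varphi(X')=Y',\qquad\varphi(X')=\varphi(X),\qquad\la X',Y'\ra=\la X,Y\ra .
\]
Thus the Legendre transform of $\varphi$ on $\cH(\cA)$ satisfies $\varphi^*(Y')=\la X,Y\ra-\varphi(X)$. By \eqref{eq:gap},
\[
\la X,Y\ra-\la X,Y'\ra=\varphi(X)+\varphi^*(Y')-\la X,Y'\ra\ge\frac1{2\beta}\|Y'-Y\|^2 .
\]
Since $\|Y'\|=\|Y\|$, this is the inequality in (2). It applies to every coupling in every algebra, and the joint law of $(X,\nabla\varphi(X))$ depends only on $\mu_0$. This proves (2), and (3) follows from Step 2 and \eqref{eq:cost}.

{\it Step 5. The constants.} For regular potentials, (4) follows from \eqref{eq:constants}. Suppose that $V_0$ is regular and $V_1$ is polynomial. For each $\tilde a\in[a_1/2,a_1)$, the construction gives a function $\varphi$ with $\beta=\sqrt{b_0/\tilde a}$. By (2), the values of $\nabla\varphi$ on tuples of law $\mu_0$ do not depend on $\tilde a$. We conclude by letting $\tilde a\uparrow a_1$.
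\end{proof}

The constants in (4) are attained by quadratic potentials. The convergence of the Brenier couplings also allows McCann's inequality to pass to the limit.

\begin{cor}\label{cor:entropy}
The optimal coupling $(X,Y)$ of Theorem \ref{thm:main} satisfies
\[
\chi\big((1-t)X+tY\big)\ge(1-t)\chi(X)+t\chi(Y),\qquad0\le t\le1 .
\]
\end{cor}

\begin{proof}
Let $\rho_t$ be the density of $x_t:=(1-t)x+t\cT_Nx$ under $\mu_0^N$. McCann's change of variables formula \cite{McC} and the concavity of $\log\det$ give
\[
\rho_t(x_t)\le\rho_0(x)^{1-t}\rho_1(\cT_Nx)^t\qquad\text{for $\mu_0^N$-almost every }x .
\]
Fix $\delta>0$, a radius $R$ at least as large as in Step 2 above, and a neighborhood $\cO$ of the law of $(1-t)X+tY$. Choose neighborhoods $\cO_i$ of $\mu_i$ such that, for all $N$, the oscillation of $V_i$ on $\Gamma_i:=\Gamma_{N,R}(\cO_i)$ is at most $\delta$. Since $\rho_i$ has total mass one, $\rho_i\le e^{\delta N^2}/\vol\Gamma_i$ on $\Gamma_i$ for $i=0,1$.

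By Theorem \ref{thm:main}(3), for large $N$ the conditions $x\in\Gamma_0$, $\cT_Nx\in\Gamma_1$ and $x_t\in\Gamma_{N,R}(\cO)$ hold together with probability at least $1/2$. So $\rho_t$ gives mass at least $1/2$ to the part of $\Gamma_{N,R}(\cO)$ where $\rho_t\le e^{\delta N^2}(\vol\Gamma_0)^{t-1}(\vol\Gamma_1)^{-t}$. Therefore
\[
\vol\Gamma_{N,R}(\cO)\ge\tfrac12e^{-\delta N^2}(\vol\Gamma_0)^{1-t}(\vol\Gamma_1)^t .
\]
Take logarithms, normalize and pass to the lower limit in $N$. Then take the infimum over $\cO$, and let $\delta\to0$ and $R\to\infty$. This proves the inequality for the $\liminf$ version of $\chi$. That version is at most $\chi$, and it equals $\chi$ at $X$ and $Y$ by Theorem \ref{thm:Jekel} and Lemma \ref{lem:truncation}.
\end{proof}

\begin{rmk}
Theorem \ref{thm:main} is a statement about von Neumann algebras. Near the semicircular law, \cite{GS14} shows in addition that the transport is analytic, and so it identifies the generated $C^*$-algebras. Our estimates are in $L^2$. We do not prove that $Y$ belongs to the $C^*$-algebra of $X$, nor that $\nabla\varphi$ is better than Lipschitz continuous.
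\end{rmk}

\begin{thebibliography}{GMMZ22}

\bibitem[BMM23]{BMM} M. Bansil, A. R. M\'esz\'aros and C. Mou. Global well-posedness of displacement monotone degenerate mean field games master equations. arXiv preprint, 2023.

\bibitem[BC17]{BC} H. H. Bauschke and P. L. Combettes. \emph{Convex analysis and monotone operator theory in Hilbert spaces}. Second edition, Springer, 2017.

\bibitem[BV01]{BV} P. Biane and D. Voiculescu. A free probability analogue of the Wasserstein metric on the trace-state space. \emph{Geom. Funct. Anal.} 11, 2001.

\bibitem[BL00]{BL} S. G. Bobkov and M. Ledoux. From Brunn--Minkowski to Brascamp--Lieb and to logarithmic Sobolev inequalities. \emph{Geom. Funct. Anal.} 10, 2000.

\bibitem[Bre91]{Bre} Y. Brenier. Polar factorization and monotone rearrangement of vector-valued functions. \emph{Comm. Pure Appl. Math.} 44, 1991.

\bibitem[Caf00]{Caf} L. A. Caffarelli. Monotonicity properties of optimal transportation and the FKG and related inequalities. \emph{Comm. Math. Phys.} 214, 2000.

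\bibitem[C\'eb13]{Ceb} G. C\'ebron. Free convolution operators and free Hall transform. \emph{J. Funct. Anal.} 265, 2013.

\bibitem[CP23]{CP} S. Chewi and A.-A. Pooladian. An entropic generalization of Caffarelli's contraction theorem via covariance inequalities. \emph{C. R. Math. Acad. Sci. Paris} 361, 2023.

\bibitem[CJR25]{CJR} M. Cirant, J. Jackson and D. F. Redaelli. A non-asymptotic approach to monotone stochastic differential games with many players. arXiv:2505.01526, 2025.

\bibitem[CDG23]{CDG} G. Conforti, A. Durmus and G. Greco. Quantitative contraction rates for Sinkhorn algorithm: beyond bounded costs and compact marginals. arXiv preprint, 2023.

\bibitem[Dab16]{Dab} Y. Dabrowski. A Laplace principle for Hermitian Brownian motion and free entropy. arXiv preprint, 2016.

\bibitem[DGS21]{DGS} Y. Dabrowski, A. Guionnet and D. Shlyakhtenko. Free transport for convex potentials. \emph{New Zealand J. Math.} 52, 2021.

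\bibitem[FGP20]{FGP} M. Fathi, N. Gozlan and M. Prod'homme. A proof of the Caffarelli contraction theorem via entropic regularization. \emph{Calc. Var. Partial Differential Equations} 59, 2020.

\bibitem[GJNP25]{GJNP} W. Gangbo, D. Jekel, K. Nam and A. Z. Palmer. Viscosity solutions in non-commutative variables. arXiv preprint, 2025.

\bibitem[GJNS22]{GJNS} W. Gangbo, D. Jekel, K. Nam and D. Shlyakhtenko. Duality for optimal couplings in free probability. \emph{Comm. Math. Phys.} 396, 2022.

\bibitem[GMMZ22]{GMMZ} W. Gangbo, A. R. M\'esz\'aros, C. Mou and J. Zhang. Mean field games master equations with nonseparable Hamiltonians and displacement monotonicity. \emph{Ann. Probab.} 50, 2022.

\bibitem[GM06]{GMS} A. Guionnet and \'E. Maurel-Segala. Combinatorial aspects of matrix models. \emph{ALEA Lat. Am. J. Probab. Math. Stat.} 1, 2006.

\bibitem[GS09]{GS09} A. Guionnet and D. Shlyakhtenko. Free diffusions and matrix models with strictly convex interaction. \emph{Geom. Funct. Anal.} 18, 2009.

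\bibitem[GS14]{GS14} A. Guionnet and D. Shlyakhtenko. Free monotone transport. \emph{Invent. Math.} 197, 2014.

\bibitem[Jek20]{Jek20} D. Jekel. An elementary approach to free entropy theory for convex potentials. \emph{Anal. PDE} 13, 2020.

\bibitem[Jek22]{Jek22} D. Jekel. Conditional expectation, entropy, and transport for convex Gibbs laws in free probability. \emph{Int. Math. Res. Not.}, 2022.

\bibitem[Jek25]{Jek25} D. Jekel. Information geometry for types in the large-$n$ limit of random matrices. arXiv preprint, 2025.

\bibitem[JLS22]{JLS} D. Jekel, W. Li and D. Shlyakhtenko. Tracial smooth functions of non-commuting variables and the free Wasserstein manifold. \emph{Dissertationes Math.} 580, 2022.

\bibitem[L\'eg21]{Leg} F. L\'eger. A gradient descent perspective on Sinkhorn. \emph{Appl. Math. Optim.} 84, 2021.

\bibitem[MBNW24]{MBNW} T. Manole, S. Balakrishnan, J. Niles-Weed and L. Wasserman. Plugin estimation of smooth optimal transport maps. \emph{Ann. Statist.} 52, 2024.

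\bibitem[McC97]{McC} R. J. McCann. A convexity principle for interacting gases. \emph{Adv. Math.} 128, 1997.

\bibitem[MM24]{MM} A. R. M\'esz\'aros and C. Mou. Mean field games systems under displacement monotonicity. \emph{SIAM J. Math. Anal.} 56, 2024.

\bibitem[PW99]{PW} S. Peng and Z. Wu. Fully coupled forward-backward stochastic differential equations and applications to optimal control. \emph{SIAM J. Control Optim.} 37, 1999.

\bibitem[Voi94]{Voi} D. Voiculescu. The analogues of entropy and of Fisher's information measure in free probability theory, II. \emph{Invent. Math.} 118, 1994.

\end{thebibliography}

\end{document}
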